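\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pt}{\operatorname{pt}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Mirror symmetry and the refined Arnol'd conjecture}
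\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use homological mirror symmetry for the elliptic curve to bound from below the number of fixed points of a symplectomorphism of the product of a Calabi--Yau manifold and a torus. No isotopy to the identity is assumed. As an application, we prove the refined Arnol'd conjecture which Abouzaid and Smith proposed for $K3\times T^2$, and extend it to tori of all dimensions and to all Calabi--Yau factors without odd cohomology. Examples show that neither hypothesis on the first factor can be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The proofs of the homological Arnol'd conjecture, from Conley and Zehnder \cite{CZ} and Floer \cite{Floer} onwards, use an isotopy from the given map to the identity. Symplectic manifolds can have many automorphisms which admit no such isotopy, although they act trivially on cohomology and have no flux. For these maps, the general tools for producing fixed points are those of Lefschetz and Nielsen. Both give nothing once the manifold has a torus factor.

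Abouzaid and Smith suggested that mirror symmetry should do better. In \cite[Appendix A]{AS} they put forward a ``refined Arnol'd conjecture'' for the product of a quartic $K3$ surface with $T^2$. It says that a cohomologically trivial symplectomorphism with vanishing flux has a fixed point, and has at least $96$ if they are all non-degenerate. They outlined an argument which is conditional on foundations for the Fukaya category of the product, and which needs both mirror symmetry for the quartic and the deformation theory of its Fukaya category.

The main observation of this paper is that one needs to know nothing about the Fukaya category of the first factor. Mirror symmetry for the $2$-torus suffices, and yields a much more general statement.

To state it, let $(M,\omega_M)$ be a closed connected symplectic manifold. We call $M$ \emph{Calabi--Yau} if $c_1(M)$ vanishes on $\pi_2(M)$. Let $T=V/\Gamma$ be a torus of real dimension $d$ with a constant symplectic form $\omega_T$, and give $Z=M\times T$ the product form $\omega$. A symplectomorphism $\phi$ of $Z$ is \emph{admissible} if $\pi_T\circ\phi$ is homotopic to $A\circ\pi_T$ for a linear symplectomorphism $A$ of $T$. When $b_1(M)=0$, every symplectomorphism is admissible (Lemma \ref{lem:admissible}). For admissible $\phi$ we can write
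\begin{equation}\label{eqn:g}
\pi_T(\phi(z))=A\,\pi_T(z)+g(z), \qquad g\colon Z\to V.
\end{equation}
Let $b\in V$ be the mean value of $g$ with respect to the symplectic volume. The \emph{affine part} of $\phi$ is
\[
\bar\phi\colon T\to T,\qquad \bar\phi(y)=Ay+b.
\]
Finally, let $\lambda(\phi)$ be the Lefschetz number of the self-map $\pi_M\circ\phi|_{M\times\{\pt\}}$ of $M$.

\begin{thm}\label{thm:main}
Let $M$ be Calabi--Yau, and let $\phi$ be an admissible symplectomorphism of $M\times T$ all of whose fixed points are non-degenerate. Then
\[
\#\Fix(\phi)\ \geq\ |\lambda(\phi)|\cdot\dim H^*(\Fix(\bar\phi);\bQ).
\]
\end{thm}

If $\phi$ acts trivially on rational cohomology, then it is admissible, $A=\id$ and $\lambda(\phi)=\chi(M)$. We say that such a map has \emph{vanishing flux} if $\bar\phi=\id$.

\begin{cor}\label{cor:arnold}
Let $M$ be Calabi--Yau with $\chi(M)\neq0$. Suppose $\phi\in\Symp(M\times T)$ acts trivially on rational cohomology and has vanishing flux. Then $\phi$ has a fixed point, and it has at least $2^d|\chi(M)|$ if they are all non-degenerate. If $H^{\mathrm{odd}}(M;\bQ)=0$, this number is the sum of the Betti numbers of $M\times T$.
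\end{cor}

For the first assertion, note that Theorem \ref{thm:main} applies to a map with no fixed points. The last assertion covers $K3$ surfaces with any Calabi--Yau symplectic form, hyperk\"ahler manifolds of $K3^{[n]}$-type, and products of these. The case of the quartic and $T^2$ is the statement proposed in \cite{AS}.

\begin{rem}
Flux is not defined in \cite{AS} for maps outside the identity component. We use the mass flow $[b]\in T$, in the sense of Fathi \cite{Fathi}. It is a homomorphism on the group of cohomologically trivial symplectomorphisms, and it extends the usual flux in the directions of $T$; see Section \ref{sec:mass}.
\end{rem}

\begin{cor}\label{cor:periodic}
Let $M$ be Calabi--Yau with $\chi(M)\neq0$. An admissible symplectomorphism of $M\times T$ has a periodic point whenever its affine part does.
\end{cor}

Both hypotheses on $M$ in the refined Arnol'd bound are needed.

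\begin{thm}\label{thm:examples}\
\begin{enumerate}
\item For a suitable K\"ahler form on $M=\bC\bP^2\#\overline{\bC\bP}{}^2$, there is a symplectomorphism of $M\times T^2$ which acts trivially on integral cohomology, has vanishing flux, and has no fixed point.
\item There is a simply connected projective Calabi--Yau threefold $M$ with a symplectomorphism which acts trivially on integral cohomology and has exactly $\sum_jb_j(M)-4$ fixed points, all non-degenerate.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:main} runs as follows. The graph of $\phi$ lifts to a Lagrangian $L$ in $M^-\times M\times\Sigma_1\times\dots\times\Sigma_d$, where each $\Sigma_i$ is a tall $2$-torus. We test $L$ against products of the diagonal of $M$ with curves in the $\Sigma_i$. If all the curves are vertical, the Floer cohomology has Euler characteristic $\pm\lambda(\phi)$. To count fixed points we must make some of them horizontal, and the Euler characteristic then vanishes. We show that each such change, made with the right local system, exactly \emph{doubles} the rank. When one curve varies, the Floer groups behave like the Ext groups of a torsion sheaf on the mirror elliptic curve. Conjugating $\phi$ by a circle of translations produces a Hamiltonian loop. Since $M$ is Calabi--Yau, the Seidel element of this loop is a scalar, which forces the sheaf to be a sum of copies of a single reduced point.

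Several ingredients have precedents. For $M$ a point, the idea of lifting the graph to a cotangent bundle is in \cite{AS}, and the passage from cotangent fibres to the zero section is due to Fukaya, Seidel and Smith \cite{FSS} and to Nadler \cite{Nadler}. Flux is studied through families over elliptic curves and algebraic tori by Seidel \cite{Seidel:flux} and Kartal \cite{Kartal}. The module of Section \ref{sec:module} is an elementary relative of the functors of Ma'u, Wehrheim and Woodward \cite{MWW}. The comparison of moving boundary conditions with the Seidel element follows Hu and Lalonde \cite{HL}; see also Leclercq \cite{Leclercq}. Proposition \ref{prop:valuation} was proved by Schwarz \cite{Schwarz} for symplectically aspherical manifolds, and by McDuff \cite{McDuff:monodromy} under additional hypotheses on the cohomology or quantum cohomology ring. The second example in Theorem \ref{thm:examples} is a six-dimensional bounding pair map. It is suggested by the computations of Seidel \cite{Seidel:twist} and Pedrotti \cite{Pedrotti} for disjoint Dehn twists.

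\begin{rem}
All the Floer theory below is classical, with bubbling excluded by general position. We also use the standard properties of genus zero Gromov--Witten invariants in Section \ref{sec:seidel}, and mirror symmetry for $T^2$ in the form of Theorem \ref{thm:hms}. The questions which the method leaves open are collected in the Appendix.
\end{rem}

\section{Mass flow}\label{sec:mass}

We collect some elementary facts. If $\phi$ and $\psi$ are admissible, then so is $\phi\psi$, and we may take $g_{\phi\psi}=A_\phi g_\psi+g_\phi\circ\psi$. Since $\psi$ preserves volume, $\phi\mapsto\bar\phi$ is a homomorphism.

Every symplectic vector field on $Z$ is the sum of a constant field $v$ on $T$, a symplectic field on $M$, and a Hamiltonian field. The $T$-components of the last two have mean zero. So for a map symplectically isotopic to the identity, $\bar\phi$ is translation by the $H^1(T;\bR)$-component of the flux, under the identification $v\mapsto\iota_v\omega_T$.

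\begin{lem}\label{lem:admissible}
If $b_1(M)=0$, every symplectomorphism of $Z$ is admissible.
\end{lem}

\begin{proof}
Since $H^1(Z;\bZ)=H^1(T;\bZ)$, we have $\pi_T\phi\simeq A\pi_T$ for some $A\in GL(\Gamma)$. It follows that $\phi^*[\omega_M]=[\omega_M]+\eta$, where $\eta=[\omega_T]-A^*[\omega_T]$. Put $\dim M=2m$ and raise both sides to the power $m+1$. The left side vanishes, and one K\"unneth component of the right side is $(m+1)[\omega_M]^m\eta$. Hence $\eta=0$.
\end{proof}

\begin{lem}\label{lem:rational}
It suffices to prove Theorem \ref{thm:main} when $[\omega_T]$ is rational.
\end{lem}

\begin{proof}
The $A$-invariant constant $2$-forms make up a subspace defined over $\bQ$. So there is an arbitrarily small $A$-invariant $\eta$ with $\omega_T+\eta$ rational. Set $\omega'=\omega+\pi_T^*\eta$. The form $\phi^*\omega'-\omega'$ is exact and $C^\infty$-small. By Moser's argument, a $C^\infty$-small perturbation of $\phi$ preserves $\omega'$. After composing it with a small translation, we may assume that its affine part is $\bar\phi$. It has the same value of $\lambda$ as $\phi$, and the same number of fixed points, all non-degenerate.
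\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}, given Theorem \ref{thm:main}]
After passing to a power, we may assume that $\bar\phi$ has a fixed point. A lift of $\phi$ to $M\times V$ induces an automorphism of $H^*(M;\bQ)$, and $\lambda(\phi^j)$ is the supertrace of its $j$-th power. By Cayley--Hamilton, the identity is a linear combination of positive powers of this automorphism. Since $\chi(M)\neq0$, we get $\lambda(\phi^j)\neq0$ for some $j\geq1$. Then $\phi^j$ has a fixed point.
\end{proof}

\section{The Seidel element}\label{sec:seidel}

Let $\Lambda$ be the Novikov field of series $\sum_{i\geq0} a_iq^{t_i}$ with $a_i\in\bC$ and real exponents $t_i\to\infty$. Write $\val$ for the lowest exponent of a series. Until Section \ref{sec:examples} we assume that $M$ is Calabi--Yau, so that $c_1(Z)$ vanishes on $\pi_2(Z)$. Put $\dim Z=2N$.

A loop $\gamma$ in $\Ham(Z)$ determines, by clutching, a fibration $P\to S^2$ with fibre $Z$. Its \emph{coupling class} $\kappa\in H^2(P;\bR)$ restricts to $[\omega]$ on the fibre and satisfies $\kappa^{N+1}=0$. The value of $\kappa$ on a section is computed using the Hamiltonian of mean zero which generates $\gamma$. The Seidel element is
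\[
S(\gamma)=\sum_\sigma ev_*[\mathcal M_\sigma]\,q^{\kappa(\sigma)}\ \in\ H_*(Z;\Lambda).
\]
Here $\mathcal M_\sigma$ is the space of pseudoholomorphic sections in the class $\sigma$, and $ev$ is evaluation in a fixed fibre. By \cite{Seidel:pi1}, this element is invertible for the quantum product; see also \cite[Section 11.4]{MS}.

Any two section classes differ by a spherical class of $Z$. So they have the same vertical Chern number, and $S(\gamma)$ is homogeneous. The quantum cohomology of $Z$ is $\bZ$-graded with $\Lambda$ in degree zero, so its elements of positive degree are nilpotent. Therefore the vertical Chern number is zero, each $\mathcal M_\sigma$ has dimension $2N$, and
\begin{equation}\label{eqn:scalar}
S(\gamma)=\zeta\,[Z]\qquad\text{for some }\zeta\in\Lambda\setminus\{0\}.
\end{equation}

\begin{prop}\label{prop:valuation}
$\val(\zeta)=0$.
\end{prop}

\begin{proof}
As in \cite{McDuff:monodromy}, we use the Gromov--Witten invariants of $P$. Let $x\in H^2(P)$ be dual to the fibre. A spherical class $\alpha$ has $c_1(P)(\alpha)=2x(\alpha)$. The invariants can be computed with an almost complex structure for which $P\to S^2$ is holomorphic. So a class $\alpha\neq0$ contributes only if $x(\alpha)>0$, or if $x(\alpha)=0$ and $\kappa(\alpha)>0$.

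Form the small quantum product of $P$ over $\Lambda[h]/(h^2)$, weighting $\alpha$ by $q^{\kappa(\alpha)}h^{x(\alpha)}$. It is associative and graded commutative, with $\deg h=4$. Write the operators of quantum multiplication by $x$ and by $\kappa$ as
\[
\sX=\sX_0+h\sX_1,\qquad \sK=\sK_0+h\sK_1.
\]
Put $\partial=q\,\frac{d}{dq}$. The divisor axiom shows that $\sX_0$ is the cup product with $x$, and that $\sK_1=\partial\sX_1$. The coefficient of $h$ in $x*x$ has degree zero. By the divisor axiom again, it counts sections through a point. Thus $x*x=\zeta h$, which gives
\begin{equation}\label{eqn:clifford}
\sX_0^2=0,\qquad \sX_0\sX_1+\sX_1\sX_0=\zeta,\qquad \sX_0\sK_1+\sK_1\sX_0=\partial\zeta.
\end{equation}
The last identity is obtained by applying $\partial$ to the second. Since $\sX$ and $\sK$ commute, we have $[\sX_0,\sK_0]=0$ and
\[
[\sX_1,\sK_0]=\sK_1\sX_0-\sX_0\sK_1=\partial\zeta-2\sX_0\sK_1.
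\]
Multiplying on the left by $\sX_0$ gives $[\sX_0\sX_1,\sK_0]=(\partial\zeta)\sX_0$. By induction,
\begin{equation}\label{eqn:commutator}
[\sX_0\sX_1,\sK_0^{N+1}]=(N+1)(\partial\zeta)\,\sX_0\sK_0^{N}.
\end{equation}

Let $a_j=\sK_0^j(1)\in H^{2j}(P;\Lambda)$. We have $\sX_1(1)=0$ and $\sX_0a_{N+1}=0$ for degree reasons. Applying \eqref{eqn:commutator} to $1$ and using \eqref{eqn:clifford}, we obtain
\[
\zeta\int_Pa_{N+1}=(N+1)(\partial\zeta)\int_Px\,a_N.
\]
Now $a_j=\kappa^j$ up to terms involving positive powers of $q$. Since $\kappa^{N+1}=0$ and $\int_Px\kappa^N=\int_Z\omega^N\neq0$, the series $\partial\zeta/\zeta$ contains only positive powers of $q$. But its constant term is $\val(\zeta)$.
\end{proof}

\section{Floer theory of the graph}

Fix an admissible $\phi$, and assume that $[\omega_T]$ is rational. A superscript minus denotes reversal of the symplectic form.

\subsection{A covering space}\label{sec:cover}
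Let $\Omega$ be the symplectic form of $V^-\times V$, and put $k=\dim\ker(A-\id)$. Choose a basis $v_1,\dots,v_d$ of $\Gamma$ whose first $k$ members span $\ker(A-\id)$. The vectors $e_i=(v_i,Av_i)$ form a basis of the integral points of the graph of $A$.

That graph and the diagonal are rational Lagrangian subspaces, and they meet in the span of $e_1,\dots,e_k$. So we can choose rational vectors $f_{k+1},\dots,f_d$ in the diagonal which are dual to $e_{k+1},\dots,e_d$, and then complete to a rational symplectic basis. After multiplying all the $f_j$ by a sufficiently divisible positive integer $\ell$, we have $f_j\in\Gamma\times\Gamma$ and
\[
\Omega(e_i,e_j)=\Omega(f_i,f_j)=0,\qquad\Omega(e_i,f_j)=\ell\,\delta_{ij}.
\]
The diagonal is spanned by $e_1,\dots,e_k,f_{k+1},\dots,f_d$.

Write points of $V\times V$ as $(0,b)+\sum_i\theta_ie_i+\sum_i(p_i/\ell)f_i$, so that $\Omega=\sum_i d\theta_i\wedge dp_i$. Dividing by the lattice spanned by the $e_i$ and $f_i$ gives a finite symplectic covering
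\[
Y=M^-\times M\times\Sigma_1\times\dots\times\Sigma_d\ \longrightarrow\ Z^-\times Z,
\qquad\Sigma_i=\bR/\bZ\times\bR/\ell\bZ .
\]
In each $\Sigma_i$ we call the circles $S_r=\{p_i=r\}$ \emph{horizontal}, and the circles $\{\theta_i=\text{const}\}$ \emph{vertical}.

The graph of $\phi$ lifts diffeomorphically to a Lagrangian submanifold $L\subset Y$. Explicitly, $z\in Z$ goes to $(\pi_M(z),\pi_M\phi(z),[y,Ay+g(z)])$, where $y\in V$ is any lift of $\pi_T(z)$. On $L$ we have
\begin{equation}\label{eqn:p}
p_i=\omega_T(Av_i,\,g(z)-b).
\end{equation}
This is a real-valued function of mean zero, and it does not depend on $\ell$. We take $\ell$ so large that $|p_i|<\ell/4$ on $L$ for every $i$.

A \emph{test brane} is a Lagrangian
\[
K=\Delta_M\times C_1\times\dots\times C_d\subset Y,
\]
where each $C_i\subset\Sigma_i$ is an oriented essential simple closed curve. Each $C_i$ carries the bounding spin structure and a \emph{unitary} local system. By this we mean a local system of finite-dimensional $\Lambda$-vector spaces whose monodromy has all its eigenvalues of valuation zero.

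\begin{lem}\label{lem:topology}\
\begin{enumerate}
\item If all the $C_i$ are vertical, the intersection number of $L$ and $K$ is $\pm\lambda(\phi)$.
\item Each component of $\Fix(\bar\phi)$ is a $k$-torus. These components correspond bijectively to those components of the preimage of $\Delta_Z$ in $Y$ which have the form $\Delta_M\times C_1\times\dots\times C_d$, with $C_i=S_0$ for $i\leq k$ and $C_i$ vertical for $i>k$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $(\theta_1,\dots,\theta_d)\colon L\cong Z\to(\bR/\bZ)^d$ is homotopic to $\pi_T$, written in the basis $v_i$. The intersection number in (1) is therefore, up to sign, that of the graph of $\pi_M\circ\phi|_{M\times\{\pt\}}$ with $\Delta_M$.

For (2), note that the torus $\{p_1=\dots=p_d=0\}\subset\prod_i\Sigma_i$ maps diffeomorphically onto the graph of $\bar\phi$. A component of the preimage of $\Delta_T$ is given by fixing the values of $p_1,\dots,p_k,\theta_{k+1},\dots,\theta_d$. It meets the first torus exactly when $p_1=\dots=p_k=0$, and the intersection is then a $k$-torus.
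\end{proof}

\subsection{Floer cohomology}\label{sec:floer}
The Lagrangians $L$ and $K$ are oriented. They are relatively spin for the background class $w_2(M)$, pulled back from the first factor. We fix the relative spin structures given by identifying their tangent bundles with the pullback of $TM$ plus a trivial bundle, and orient moduli spaces as in \cite[Chapter 8]{FOOO}.

Choose a generic compatible almost complex structure $J_M$ on $M$, and a constant one $J_T$ on $T$. Put $J_Z=J_M\oplus J_T$. Simple $J_M$-spheres are regular and have Chern number zero, and spheres in $T$ are constant. Hence the points lying on non-constant spheres form a set of codimension at least $4$, both in $M$ and in $Z$. Here codimension refers to a cover by countably many images of smooth manifolds.

Let $J_L$ be the lift of $(-J_Z)\oplus\phi_*J_Z$ to $Y$. A disc with boundary on $L$ projects to a pair $(u_1,u_2)$ of discs in $Z$, and $u_1$ and $\phi^{-1}u_2$ glue to form a sphere. The Maslov index of the disc is twice the Chern number of this sphere, so it vanishes. If the disc is $J_L$-holomorphic, the sphere is $J_Z$-holomorphic. Thus the boundaries of non-constant $J_L$-holomorphic discs sweep out a set of codimension at least $4$ in $L$. The same statements hold for $K$, for any almost complex structure which is the product of $(-J_M)\oplus J_M$ with structures on the $\Sigma_i$. This is because $\pi_2(\Sigma_i,C_i)=0$.

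Our domains are strips $\bR\times[0,1]$, possibly with punctures on the upper boundary. The lower boundary maps to $L$, and the upper boundary to test branes. We use domain-dependent almost complex structures and Hamiltonian terms, as in \cite[Sections 8 and 9]{Seidel:book}, subject to two conditions.
\begin{itemize}
\item On a closed collar of the lower boundary, the almost complex structure is $J_L$ and there is no Hamiltonian term.
\item On a closed collar of the upper boundary, the data are the product of $(-J_M)\oplus J_M$, with no Hamiltonian term, and of data on the individual $\Sigma_i$.
\end{itemize}
Elsewhere the data are unconstrained.

\begin{lem}\label{lem:nobubbles}
For generic data, the moduli spaces of dimension at most one are regular, and sequences of bounded energy in them develop no sphere or disc bubbles. This applies also to parametrised moduli spaces.
\end{lem}

\begin{proof}
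This is the general position argument of Hofer and Salamon \cite{HS}, with boundary. Let $w$ be a point of the domain and $y\in Y$. Call $(w,y)$ \emph{bad} if $y$ lies on a non-constant $J_w$-sphere, or if $w$ is a boundary point and $y$ lies on the boundary of a non-constant $J_w$-disc. The bad set has codimension at least $4$. Over the collars this was shown above, with codimension measured inside the Lagrangian over a boundary point. Over the rest of the domain it holds for generic data, since all spheres have Chern number zero.

Perturbations in the unconstrained region make the universal moduli spaces regular, and their evaluation maps submersive. So for generic data, the graphs of the solutions in a family of dimension at most one miss the bad set. The same is true of the stationary strips given by Hamiltonian chords.

Now remove all bubbles from a Gromov limit. The bubbles have index zero, so what remains is a possibly broken solution of the original index. Each of its components is stationary or belongs to a family of dimension at most one. It therefore misses the bad set, and no bubble can have been attached to it.
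\end{proof}

We count a solution $u$ with its sign, with the weight $q^{\int u^*\omega_Y}$, and with parallel transport along its upper boundary. This defines a finite-dimensional $\bZ/2$-graded vector space $HF(L,K)$. Continuation maps show that it does not depend on the data. If $L$ and $K$ are transverse and the local systems have rank one, then taking a small Hamiltonian term gives
\begin{equation}\label{eqn:bounds}
|L\cdot K|\ \leq\ \dim HF(L,K)\ \leq\ \#(L\cap K).
\end{equation}
The first inequality holds without transversality.

\subsection{Varying one curve}\label{sec:module}
Fix an index $i$, and fix the curves $C_j$ for $j\neq i$ together with rank one local systems on them. Write $\Sigma=\Sigma_i$ and $Y=Y'\times\Sigma$, so that the test branes take the form $K'\times C$. Let $\sF(\Sigma)$ be the Fukaya category of graded essential simple closed curves with unitary local systems, as in \cite[Section 3]{Haug}.

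\begin{lem}\label{lem:module}
The assignment $C\mapsto HF(L,K'\times C)$ extends to a $\Lambda$-linear functor $\cH$ from $D\sF(\Sigma)$ to finite-dimensional $\bZ/2$-graded vector spaces. It takes exact triangles to six-term exact sequences.
\end{lem}

\begin{proof}
We make the complexes $CF(L,K'\times C)$ into an $A_\infty$-module over $\sF(\Sigma)$. For objects $C^0,\dots,C^n$, consider strips with $n$ punctures on the upper boundary. These divide it into arcs, which we map to $K'\times C^0,\dots,K'\times C^n$. On a collar of the upper boundary, containing the ends at these punctures, we use a fixed product almost complex structure on $Y'$ with no Hamiltonian term in $Y'$. On the ends we use the Floer data of $\sF(\Sigma)$ in the factor $\Sigma$. When a group of punctures collides, we require the data on the resulting bubble to be the product of the fixed structure on $Y'$ with the perturbation data defining $\sF(\Sigma)$.

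At a puncture, the $\Sigma$-component of a solution converges to a generator of $CF(C^{j-1},C^j)$. The $Y'$-component is holomorphic with boundary on $K'$, so it extends over the puncture. We put no constraint on its value there. The asymptotic condition is thus a clean copy of $K'$. Counting rigid solutions gives maps
\[
CF(C^{n-1},C^n)\otimes\dots\otimes CF(C^0,C^1)\otimes CF(L,K'\times C^0)\to CF(L,K'\times C^n).
\]

A one-dimensional moduli space can degenerate in two ways. The strip may break into two strips, or consecutive punctures may collide. In the second case the bubble is a pair consisting of a polygon in $\Sigma$ and a stable holomorphic disc in $(Y',K')$. If that disc were non-constant, the principal component would meet the bad set at the point of collision. This is excluded exactly as in Lemma \ref{lem:nobubbles}, so the disc is constant.

Constant discs are regular, and evaluation identifies their moduli space with $K'$ as an oriented manifold. The boundary stratum, which is a fibre product over $K'$, is therefore the product of a space of strips with a space of polygons in $\Sigma$. Gluing at a clean intersection \cite[Chapter 7]{FOOO} then yields the module equations.

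The unit of $C$ is defined by counting once-punctured discs in $\Sigma$. Gluing these into the puncture of a strip gives a continuation map of $CF(L,K'\times C)$. So the unit acts as the identity on cohomology. Finally, an $A_\infty$-module extends to twisted complexes and takes cones to cones \cite[Section 3]{Seidel:book}. We let $\cH$ be the cohomology of this extension.
\end{proof}

\section{Rotating a 2-torus factor}

We keep the notation of Section \ref{sec:module}, and write $(\theta,p)$ and $v$ for $(\theta_i,p_i)$ and $v_i$. Let $\cE$ be a unitary local system on the horizontal circle $S_r$. Its monodromy $\mu$ is an automorphism of $\cE$, and so acts on $HF(L,K'\times(S_r,\cE))$. The next result is the heart of the argument.

\begin{prop}\label{prop:rotation}
Let $|r|<\ell/4$. There is a scalar $\xi_r\in\Lambda$, independent of $\cE$ and with $\val(\xi_r)=\pm r$, such that $\mu$ acts on $HF(L,K'\times(S_r,\cE))$ as multiplication by $\xi_r$.
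\end{prop}

Let $\rho_t$ be the circle action $\theta\mapsto\theta+t$ on $Y$. It preserves $K=K'\times S_r$. It covers the action $(\tau_{tv},\tau_{tAv})$ on $Z^-\times Z$, where $\tau$ denotes translation in $T$. Hence $L_t=\rho_t(L)$ is a lift of the graph of
\[
\phi_t=\tau_{tAv}\circ\phi\circ\tau_{-tv}.
\]
The Lagrangian isotopy $L_t$ is generated by the $1$-forms $dp|_{L_t}$. By \eqref{eqn:p}, the function $p$ is single-valued on $L_t$ and has mean zero. Therefore
\[
\gamma_t=\phi_t\circ\phi^{-1}
\]
is a loop in $\Ham(Z)$. Its Hamiltonian of mean zero is $p|_{L_t}$, transported to $Z$ by the second projection. This is where the definition of $b$ is used.

Fix a Floer datum for $(L,K)$ whose Hamiltonian term is so small that all chords lie in $\{|p|<\ell/2\}$. Choose a non-decreasing function $\beta\colon\bR\to[0,1]$ which equals $0$ for $s\ll0$ and $1$ for $s\gg0$. For $a\in[0,1]$, consider strips with
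\begin{equation}\label{eqn:moving}
u(s,0)\in L_{a\beta(s)},\qquad u(s,1)\in K.
\end{equation}
We use the given Floer datum for $s\ll0$, and its push-forward by $\rho_a$ for $s\gg0$. Near a boundary point labelled by $L_t$ we use $(\rho_t)_*J_L$. Since $J_Z$ is translation invariant, this is the lift of $(-J_Z)\oplus(\phi_t)_*J_Z$, so Lemma \ref{lem:nobubbles} still applies. The topological energy of a solution is
\[
E_a(u)=\int u^*\omega_Y+\int_\bR p(u(s,0))\,a\beta'(s)\,ds .
\]
It differs from the geometric energy by a bounded amount. Counting rigid solutions for $a=1$, with weight $q^{E_1(u)}$, defines an endomorphism $\Phi$ of $HF(L,K)$. We compute it in two ways.

\begin{lem}\label{lem:first}
$\Phi=\pm q^{r}\mu^{\pm1}$, with signs independent of $\cE$.
\end{lem}

\begin{proof}
Consider the moduli space parametrised by $a\in[0,1]$, with translation invariant data at $a=0$. The limit of a solution as $s\to+\infty$ is $\rho_a(x)$, where $x$ is a chord from $L$ to $K$.

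We first compute the variation of $E_a$ along a path in this moduli space. The pullback of $\omega_Y$ under $(t,y)\mapsto\rho_t(y)$ to $\bR\times L$ is $dt\wedge dp$. By Stokes' theorem, the lower boundary and the second term of $E_a$ together contribute $p(x(0))\,da$. The upper boundary and the end at $-\infty$ contribute nothing. The rotating chord contributes $(p(x(1))-p(x(0)))\,da$. Since $p(x(1))=r$, the quantity $E_a(u)-ar$ is locally constant.

The parallel transport along the upper boundary of $u$, joined to the arc $\{\rho_t(x(1))\}_{0\leq t\leq a}$, is also locally constant. We identify the orientation lines of $x$ and $\rho_a(x)$ by transport along the same path of chords. Count the rigid elements of the parametrised moduli space using these identifications and the weight $q^{E_a(u)-ar}$. This gives a chain homotopy between the maps defined in the same way at $a=0$ and at $a=1$.

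At $a=0$ the map is the identity. At $a=1$ the added arc is a full orbit of $\rho$, and contributes $\mu^{\pm1}$. The orientation line returns multiplied by the sign by which the lift of the isotopy $\rho_t$ acts, at time one, on the relative spin structure of $K$. As $K$ is connected, this sign is the same for every $x$. Hence $\id=\pm q^{-r}\mu^{\pm1}\Phi$ on cohomology.
\end{proof}

\begin{lem}\label{lem:second}
$\Phi=\pm\zeta\cdot\id$, where $\zeta$ is the scalar \eqref{eqn:scalar} of the loop $\gamma$, suitably oriented.
\end{lem}

\begin{proof}
Take $a=1$ in \eqref{eqn:moving}, and let the support of $\beta'$ shrink to $s=0$. Choose the data so that in the limit a disc splits off at the boundary point $(0,0)$. The strip then has the fixed boundary conditions $(L,K)$ and the original Floer datum. The disc has the moving boundary condition $\{L_t\}_{0\leq t\leq1}$. On the disc we use no Hamiltonian term, and an almost complex structure lifted from a product $(-J'_w)\oplus J''_w$ on $Z^-\times Z$. This is consistent with the prescribed values near the boundary, and we take $J'_w$ and $J''_w$ generic in the interior.

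A solution on the disc projects to a pair $(u_1,u_2)$ of discs in $Z$, satisfying $u_2=\gamma_t(\phi\,u_1)$ on the boundary. Reverse the orientation of the domain of $u_1$. Then $(\phi\,u_1,u_2)$ is exactly a pseudoholomorphic section of the fibration $P\to S^2$ with clutching loop $\gamma$. Conversely, a section gives a disc in $Z^-\times Z$. This has a unique lift to $Y$ whose boundary begins on $L$, and by uniqueness of path lifting the boundary then follows the $L_t$.

Under this correspondence, the energy of the disc is its area plus the boundary integral of the Hamiltonian of mean zero. This is the value of the coupling class on the section. The orientations of the two moduli spaces may differ. Adding a sphere changes their ratio by $(-1)^{w_2}$, and $w_2(Z)$ vanishes on $\pi_2(Z)$, so they differ by a single overall sign. By \eqref{eqn:scalar}, the spaces of discs have dimension $2N=\dim L$, and evaluation at the node has weighted degree $\pm\zeta$.

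It follows that a nodal configuration is rigid only if its strip component has index zero, and so is stationary. For each chord $x$, the weighted number of discs through $x(0)$ is $\pm\zeta$. The moduli space parametrised by the degeneration gives a chain homotopy between the map defining $\Phi$ and $\pm\zeta\cdot\id$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rotation}]
By Lemmas \ref{lem:first} and \ref{lem:second}, the monodromy $\mu$ acts as $\xi_r=\pm(q^{-r}\zeta)^{\pm1}$. Its valuation is $\pm r$, by Proposition \ref{prop:valuation}.
\end{proof}

For $\xi\in\Lambda$ of valuation zero, let $(S_r,\xi)$ denote $S_r$ with the rank one local system of monodromy $\xi$. Let $(S_r,\xi^{(2)})$ denote $S_r$ with the rank two local system whose monodromy is a Jordan block with eigenvalue $\xi$.

\begin{cor}\label{cor:support}
$\cH(S_r,\xi)=0$ unless $(S_r,\xi)=(S_0,\xi_0)$. Moreover,
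\[
\dim\cH(S_0,\xi_0^{(2)})\leq\dim\cH(S_0,\xi_0).
\]
\end{cor}

\begin{proof}
If $\ell/4\leq|r|\leq\ell/2$, then $K'\times S_r$ is disjoint from $L$. If $|r|<\ell/4$ and $\cH(S_r,\xi)\neq0$, then $\xi=\xi_r$ by Proposition \ref{prop:rotation}. Comparing valuations gives $r=0$.

For the second statement, consider the exact sequence of local systems
\[
0\to\xi_0\stackrel{\iota}{\longrightarrow}\xi_0^{(2)}\stackrel{\pi}{\longrightarrow}\xi_0\to0,
\]
normalised so that $\iota\pi=\mu-\xi_0$. The maps $\iota$ and $\pi$ induce maps of Floer cohomology groups, and Proposition \ref{prop:rotation} says that $\iota_*\pi_*=0$. The long exact sequence then gives
\begin{align*}
\dim\cH(S_0,\xi_0^{(2)})&=\rk\iota_*+\rk\pi_*\\
&\leq\rk\iota_*+\dim\ker\iota_*=\dim\cH(S_0,\xi_0).\qedhere
\end{align*}
\end{proof}

\section{Mirror symmetry and doubling}

\subsection{The elliptic curve}
We use mirror symmetry for the $2$-torus in the following form. It goes back to Polishchuk and Zaslow \cite{PZ}, and was proved over $\Lambda$ in \cite[Section 6]{AS}. The version with unitary local systems, including the dictionary between objects, is due to Haug \cite{Haug}. Changing the area of the torus amounts to rescaling the exponents of $q$.

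\begin{thm}\label{thm:hms}
Let $F\subset\Sigma$ be a vertical circle, with the trivial local system. There are an elliptic curve $E$ over $\Lambda$ and an exact $\Lambda$-linear equivalence $D\sF(\Sigma)\simeq D^b(E)$ with the following properties, up to shifts.
\begin{enumerate}
\item $F$ corresponds to $\cO_E$.
\item The objects $(S_r,\xi)$, for $r\in\bR/\ell\bZ$ and $\val(\xi)=0$, correspond bijectively to the skyscraper sheaves $\cO_e$ of the closed points $e\in E$.
\item If $(S_r,\xi)$ corresponds to $\cO_e$, then $(S_r,\xi^{(2)})$ corresponds to its non-trivial self-extension $\cO_{2e}$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:doubling}
For any vertical circle $F\subset\Sigma$,
\[
\dim HF(L,K'\times(S_0,\xi_0))=2\dim HF(L,K'\times F).
\]
\end{prop}

\begin{proof}
Regard $\cH$ as a functor on $D^b(E)$, and let $e\in E$ correspond to $(S_0,\xi_0)$. By Corollary \ref{cor:support}, the functor $\cH$ kills every other skyscraper sheaf. It therefore kills every torsion sheaf whose support does not contain $e$.

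Choose a point $\infty\neq e$, and put $R=\Gamma(E\setminus\{\infty\},\cO_E)$. The inclusions $\cO(n\infty)\to\cO((n+1)\infty)$ become isomorphisms under $\cH$. So the finite-dimensional space $U=\cH(\cO_E)$ is an $R$-module: a function $f$ with a pole of order $n$ at $\infty$ acts through the morphism $f\colon\cO\to\cO(n\infty)$. For $f\neq0$, the cokernel of this morphism is the torsion sheaf $R/(f)$. The exact sequence of the corresponding triangle gives
\begin{equation}\label{eqn:kernel}
\dim\cH(R/(f))=2\dim\ker(f\colon U\to U).
\end{equation}

If $f(e)\neq0$, the left side vanishes, and so $f$ acts invertibly. Thus $U$ is a module of finite length over the local ring of $E$ at $e$. Now take $f\in R$ with a simple zero at $e$. It acts nilpotently on $U$, and \eqref{eqn:kernel} applied to $f$ and $f^2$ gives
\[
\dim\cH(\cO_e)=2\dim\ker f,\qquad\dim\cH(\cO_{2e})=2\dim\ker f^2 .
\]
The inequality in Corollary \ref{cor:support} forces $\ker f^2=\ker f$. A nilpotent operator with this property is zero. Hence $\dim\cH(\cO_e)=2\dim U$.
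\end{proof}

\subsection{The fixed point estimate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:rational}, we may assume that $[\omega_T]$ is rational. Fix a component of $\Fix(\bar\phi)$. By Lemma \ref{lem:topology}(2), it determines a component
\[
K=\Delta_M\times S_0\times\dots\times S_0\times F_{k+1}\times\dots\times F_d
\]
of the preimage of the diagonal, where the $F_j$ are vertical. Choose any vertical circles $F_1,\dots,F_k$ in the remaining factors, and put
\[
K_0=\Delta_M\times F_1\times\dots\times F_d,
\]
with trivial local systems. By Lemma \ref{lem:topology}(1) and \eqref{eqn:bounds}, we have $\dim HF(L,K_0)\geq|\lambda(\phi)|$.

For $i=1,\dots,k$ in turn, obtain $K_i$ from $K_{i-1}$ by replacing $F_i$ with $S_0$, carrying the rank one local system supplied by Proposition \ref{prop:doubling}. Each step doubles the dimension of Floer cohomology. The submanifold underlying $K_k$ is $K$, and it is transverse to $L$ because the fixed points of $\phi$ are non-degenerate. Therefore
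\[
\#(L\cap K)\ \geq\ \dim HF(L,K_k)\ =\ 2^k\dim HF(L,K_0)\ \geq\ 2^k|\lambda(\phi)|.
\]

The Lagrangian $L$ maps bijectively to the graph of $\phi$. So the points of $L\cap K$ give distinct fixed points of $\phi$, and different components $K$ give disjoint sets of fixed points. Each component of $\Fix(\bar\phi)$ has total Betti number $2^k$. Summing over the components proves the theorem.
\end{proof}

\section{Two counterexamples}\label{sec:examples}

This section proves Theorem \ref{thm:examples}. It uses no Floer theory.

\subsection{A Hirzebruch surface times a torus}
For large $a$, let $M$ be the toric surface with moment map $(H,I)$ and moment polygon
\[
0\leq H\leq1,\qquad I\geq0,\qquad I':=a-H-I\geq0 .
\]
This is $\bC\bP^2\#\overline{\bC\bP}{}^2$. The flows of $H$ and $I$ have period one, and the flow $\psi^t$ of $H$ rotates the fibres of the ruling. The mean value of $H$ is
\[
\bar H=\frac{3a-2}{6a-3}\in(0,\tfrac12).
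\]
Let $T^2=\bR^2/\bZ^2$ carry the form $d\theta\wedge dp$. With the convention $\iota_{X_H}\omega_M=dH$, the map
\[
\phi_0(x,\theta,p)=(\psi^\theta(x),\ \theta,\ p-H(x)+\bar H)
\]
is a symplectomorphism of $M\times T^2$. It acts trivially on $H^1$ and $H^2$, which generate the integral cohomology ring. Its affine part is the identity.

For any $f\in\Ham(M)$, the map $\phi=\phi_0\circ(f\times\id)$ has the same properties. Since $|H-\bar H|<1$, a fixed point $(x,\theta,p)$ of $\phi$ satisfies
\begin{equation}\label{eqn:leafwise}
H(x)=\bar H,\qquad\psi^\theta(f(x))=x .
\end{equation}
We choose $f$ so that these equations have no solution.

Put $R=(a-1)/2$. The regions $\{I<R\}$ and $\{I'<R\}$ are disjoint. Each is equivariantly symplectomorphic to the product of a sphere, with moment map $H$, and a disc of area $R$, with moment map $I$ or $I'$. On the set where $I,I'>0$, let $\alpha\in\bR/\bZ$ be the angle coordinate conjugate to $I$. It is invariant under $\psi^t$, and in each of the two regions it agrees up to sign with the angle on the disc.

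Let $G$ be a function on the sphere whose time-one map is a half-turn exchanging the poles. This map takes $H$ to $1-H$. Choose a cut-off function $\beta$ which is supported in $[0,R)$, equals $1$ near $0$, and satisfies $|\beta'|\leq2/R$. Let $f_1$ be the time-one map of the Hamiltonian which equals $\beta(I)G$ on the first region, $\beta(I')G$ on the second, and zero elsewhere. It preserves $I$ on the first region and $I'$ on the second. It changes $\alpha$ by at most $2\max|G|/R$, which is less than $1/4$ for large $a$. Let $f$ be $f_1$ followed by the time-$\frac12$ map of $I$.

If $I(x)$ and $I'(x)$ are both positive, then $\alpha(f(x))-\alpha(x)\in(\frac14,\frac34)$, so \eqref{eqn:leafwise} fails. Otherwise $H(f(x))=1-H(x)$, and \eqref{eqn:leafwise} fails because $\bar H\neq\frac12$. This proves Theorem \ref{thm:examples}(1).

\subsection{A Calabi--Yau threefold}
Let $Q\subset\bC\bP^4$ be the quadric $x_0^2=x_1^2+\dots+x_4^2$. Take a sextic $f=\sum_jc_jx_j^6$ whose coefficients are positive, generic, and close to $(1,0,1,1,1)$. By Bertini's theorem, its zero set in $Q$ is smooth. The double cover
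\[
M=\{y^2=f\}\longrightarrow Q
\]
is a smooth projective threefold with trivial canonical bundle. By the Lefschetz theorem for cyclic covers \cite{Cornalba}, it is simply connected with $H_2(M;\bZ)\cong\bZ$. By Poincar\'e duality, all its homology is then torsion free. Give $M$ a K\"ahler form which changes sign under complex conjugation.

The real locus of $Q$ is a $3$-sphere on which $f>0$. So the real locus of $M$ consists of two disjoint Lagrangian spheres $S_+$ and $S_-$.

\begin{lem}\label{lem:spheres}
With suitable orientations $[S_+]=[S_-]$, and this class is primitive.
\end{lem}

\begin{proof}
Orient both spheres as lifts of the real locus of $Q$. Their sum is the transfer of a class in $H_3(Q;\bZ)=0$. Reversing one orientation gives the first claim.

In the chart $x_0=1$, consider the copy of $\bR^3$ in $Q$ given by
\[
(x_1,x_2,x_3,x_4)=\big(\sqrt{1+|t|^2},\ it_2,\ it_3,\ it_4\big).
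\]
It meets the real locus only at $t=0$, and does so transversely. On it, $f=c_0+c_1(1+|t|^2)^3-\sum_{j\geq2}c_jt_j^6$ is real. For small $c_1$, the set $\{f\geq0\}$ is a smooth ball around $t=0$. The preimage of this ball in $M$ is a $3$-sphere meeting $S_+$ transversely in one point.
\end{proof}

Choose disjoint Weinstein neighbourhoods of $S_\pm$. Let $\varrho$ be the length of a covector for the round metric of radius one. Away from the zero section, $\varrho$ generates a free circle action of period $2\pi$. The Dehn twist $\tau_\pm$ in $S_\pm$ is antipodal on the zero section, and elsewhere acts by this circle action through an angle $\vartheta(\varrho)$. We take $\vartheta$ non-increasing, equal to $\pi$ near $0$, positive for $\varrho<\varrho_0$, and zero for $\varrho\geq\varrho_0$. By Lemma \ref{lem:spheres} and the Picard--Lefschetz formula, $\tau_+\tau_-^{-1}$ acts trivially on $H^*(M;\bZ)$.

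Let $W$ be the complement of the two regions $\{\varrho<\varrho_0\}$. It is a simply connected $6$-dimensional cobordism between copies $\partial_\pm W$ of $S^2\times S^3$, and
\[
H_*(W,\partial_+W)\cong H_*(M\setminus S_-,\,S_+).
\]
Since $[S_-]$ is primitive, the map $H_*(M)\to H_*(M,M\setminus S_-)\cong\bZ^2$ is onto. So $H_*(M\setminus S_-)$ is a direct summand of $H_*(M)$, of corank two. Since $[S_+]$ is primitive, $H_*(S_+)$ embeds in it as a direct summand. Hence $H_*(W,\partial_+W)$ is free of rank $\sum_jb_j(M)-4$. By Smale's handle cancellation theory \cite{Smale}, there is a Morse function $h$ on the cobordism $(W;\partial_+W,\partial_-W)$ with exactly this number of critical points.

We may assume that $h=\text{const}\pm\varrho$ near $\partial_\pm W$. Extend $h$ over the two regions as a function of $\varrho$ which is constant near the zero section. Take it non-decreasing around $S_+$ and non-increasing around $S_-$. Let $\phi$ be the composition of $\tau_+\tau_-^{-1}$ with the time-$\delta$ map of $h$, for small $\delta>0$.

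On the two regions, $\phi$ is antipodal on the zero section. Elsewhere on them it acts through the angle $\pm(\vartheta+\delta|h'|)$, whose absolute value lies in $(0,2\pi)$. So $\phi$ has no fixed points there. On $W$ it is the time-$\delta$ map of $h$. Its fixed points there are the critical points of $h$, and they are non-degenerate. This proves Theorem \ref{thm:examples}(2).

\appendix
\section{Speculation}

Three questions remain open, and nothing in this appendix is claimed as a result.

First, our method sees the factor $M$ only through a Lefschetz number. Theorem \ref{thm:examples}(2) shows that this cannot be replaced by the total Betti number for Calabi--Yau threefolds. It may be possible for hyperk\"ahler manifolds with odd cohomology, such as generalised Kummer varieties. For these, Corollary \ref{cor:arnold} gives fixed points but falls short of the Arnol'd bound.

Second, a general compact K\"ahler manifold with trivial canonical class is only a finite quotient of a product of the kind considered here. A sharp bound for the quotient would need an equivariant form of Proposition \ref{prop:doubling}, in which all the circles are treated at once.

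Third, Theorem \ref{thm:main} is a statement about Floer cohomology and does not produce isotopies. Already for $M$ a point and $T=T^4$, we do not know whether a symplectomorphism with trivial affine part must be Hamiltonian. This is the analogue for graphs of the question, left open by \cite{AS}, of whether a Lagrangian genus two surface of Maslov class zero in $T^4$ is Hamiltonian isotopic to a surgery of two linear tori.

\end{document}
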